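\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{coralpha}[thmalpha]{Corollary}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}

\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\supp}{supp}
\newcommand{\fgpBim}{{\sf Bim_{fgp}}}
\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}\newcommand{\cZ}{\mathcal Z}
\newcommand{\bA}{\mathbf A}\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}\newcommand{\bD}{\mathbf D}
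\newcommand{\bE}{\mathbf E}\newcommand{\bG}{\mathbf G}
\newcommand{\bK}{\mathbf K}\newcommand{\bN}{\mathbf N}
\newcommand{\bP}{\mathbf P}
\newcommand{\bbM}{\mathbb M}\newcommand{\bbN}{\mathbb N}
\newcommand{\bbQ}{\mathbb Q}\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Nbar}{\overline{\mathbb N}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\textbf{AF Models for Hyperfinite Quantum Symmetries}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that every action of a countable unitary tensor category on the hyperfinite $\rm II_1$-factor $R$ is the weak closure of an action on a simple unital AF algebra with a unique trace. No amenability is assumed. In particular, every finite index hyperfinite subfactor is the weak closure of an inclusion of such AF algebras with the same index and standard invariant. We also prove that every outer action of a countable discrete (quantum) group on $R$ leaves invariant a weakly dense copy of the Jiang--Su algebra.
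\end{abstract}

\section*{Introduction}

Subfactor theory began with the hyperfinite $\rm II_1$-factor $R$ \cite{Jon83}, and some of its hardest questions still concern $R$. Popa proved that a strongly amenable hyperfinite subfactor is determined by its standard invariant \cite{Pop94}. Without amenability this fails badly: already at index $6$, one standard invariant is shared by a continuum of non-isomorphic irreducible subfactors \cite{BNP07,BV15}. It is not even known which standard invariants occur (see the introduction of \cite{Kit26}).

Watatani carried index theory over to C*-algebras \cite{Wat90}. Hern\'andez Palomares and Nelson \cite{HPN} did the same for the description of discrete subfactors due to C.~Jones and Penneys \cite{JP19}. In both settings, the analytic content of an irreducible inclusion is an outer action of a unitary tensor category (UTC) on the smaller algebra. In \cite{HPN}, abstract standard invariants are realized over the simple monotracial C*-algebras of \cite{HHP20}, whose weak closures are free group factors. The C*-algebras that correspond to $R$ are instead the simple \emph{nuclear} monotracial ones, and the most basic of these are AF. An action on such an algebra extends to $R$. We ask whether all quantum symmetries of $R$ arise in this way.

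This is known in some amenable situations. For finite depth subfactors it follows from Popa's generating tunnel \cite{Pop90}, which underlies the AF-actions classified in \cite{CHPJ24}. Sato studied invariant nuclear subalgebras for actions of amenable groups \cite{Sat11}. Outside amenability there are particular constructions, such as Bernoulli shifts and Kitamura's recent actions of certain discrete quantum groups on the Jiang--Su algebra $\cZ$ \cite{Kit26}. There are also general existence theorems for actions on Kirchberg algebras \cite{Kit24,GKN26}, and for amenable group actions on stably finite algebras \cite{Suz22}, but these do not produce actions on $R$. To our knowledge, it was not known whether an arbitrary action of a non-amenable group or category on $R$ has any invariant weakly dense nuclear C*-subalgebra. We show that it has one of the best possible kind.

\begin{thmalpha}[{Theorem~\ref{thm:AF}}]\label{thmalpha:AF}
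Every action of a countable UTC on $R$ is the weak closure of an action on a simple unital AF algebra with a unique trace. If the given action is outer, then so is the action on the AF algebra.
\end{thmalpha}

The given action is reproduced exactly, without tensoring or perturbing it. Thus the whole range of hyperfinite subfactors, including the unclassifiable families above, is present among inclusions of AF algebras.

\begin{coralpha}[{Corollary~\ref{cor:subfactor}}]\label{coralpha:subfactor}
Let $N\subset M$ be a finite index inclusion of hyperfinite $\rm II_1$-factors. There are simple unital monotracial AF algebras $A\subset B$, weakly dense in $N$ and $M$, such that $E_N$ restricts to a conditional expectation $B\twoheadrightarrow A$ of Watatani index $[M:N]$. The two inclusions have the same standard invariant.
\end{coralpha}

The same holds for the smaller algebra of a discrete inclusion of infinite index.

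\begin{coralpha}[{Corollary~\ref{cor:discrete}}]\label{coralpha:discrete}
Every extremal irreducible discrete subfactor $R\subset M$ with separable predual is the weak closure of an irreducible C*-discrete inclusion $A\subset B$ with the same standard invariant, where $A$ is a simple unital monotracial AF algebra.
\end{coralpha}

We deduce these statements from Theorem~\ref{thm:main}, which allows one to prescribe the $K$-theory of the dense subalgebra. A different choice gives the following result, which is new for ordinary groups. It can be read as a noncommutative counterpart of the Jewett--Krieger theorem, with $\cZ$ in place of the Cantor set.

\begin{thmalpha}[{Theorem~\ref{thm:Z}}]\label{thmalpha:Z}
Every outer action of a countable discrete group, or of a countable discrete quantum group, on $R$ leaves invariant a weakly dense unital C*-subalgebra isomorphic to $\cZ$.
\end{thmalpha}

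We do not decide which categories act on $R$. Theorem~\ref{thmalpha:AF} shows that they are exactly the categories that act on infinite dimensional simple monotracial AF algebras (Corollary~\ref{cor:equivalence}).

The difficulty is that hyperfiniteness provides approximations in the trace norm, whereas nuclearity requires them in the operator norm, and the approximating algebras are not invariant. The two norms differ only on a projection of small trace, so we multiply our generators by a slowly varying cutoff that vanishes there. This yields nuclear approximations, but it also creates ideals and new traces. To remove them we add an operator that carries the cut region into the uncut one, in general position with respect to its translates. This operator comes from Popa's local quantization principle. The relations satisfied by the cutoff and this operator define a Toeplitz algebra (Construction~\ref{const:flat}). It has strict comparison, it has the prescribed $K$-theory, and it carries a canonical contraction (Proposition~\ref{prop:lift}). The contraction lets us repeat the procedure without losing earlier estimates. A Baire category argument carries out the repetition, and the classification of simple nuclear C*-algebras identifies the result.

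Several ingredients are borrowed. The Toeplitz algebra is an instance of Pimsner's construction \cite{Pim97}. Its use to produce simple algebras goes back to Kumjian \cite{Kum04} and, equivariantly, to Ozawa--Suzuki \cite{OS21} and Kitamura \cite{Kit24}. The cutoff is the familiar construction of quasicentral approximate units, and the category argument is a form of model-theoretic forcing \cite{FHL21}.

\tableofcontents

\section{Preliminaries}

\subsection{Conventions and quoted results}

We follow \cite{HPN} for UTCs, the category $\fgpBim(A)$, and C*-discrete inclusions. An \textbf{action} of $\cC$ on $A$ is a unitary tensor functor $F\colon\cC\to\fgpBim(A)$, and it is \textbf{outer} if it is fully faithful. Passing to bounded vectors identifies $\fgpBim(R)$ with the category of bifinite Hilbert space bimodules. We write $\tau$ for the normalized trace of a $\rm II_1$-factor.

\begin{defn}\label{defn:model}
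A \textbf{model} of an action $F\colon\cC\to\fgpBim(R)$ consists of a weakly dense unital C*-subalgebra $A\subset R$ and $A$-$A$ sub-bimodules $F_A(X)\subset F(X)$, with $F(X)=F_A(X)R$, which form an action of $\cC$ on $A$ with the inner products, morphisms and tensorators of $F$. We then call $F$ the \textbf{weak closure} of $F_A$.
\end{defn}

We call $\cC$ \textbf{countable} if $\Irr(\cC)$ is. We discard the zero object, and take the objects of $\cC$ to be the finite words in a countable set of representatives of the remaining isomorphism classes. The tensor product is concatenation, written $XY$, and the unit $1$ is the empty word. Thus $\cC$ is strict and $X\mapsto XU$ is injective.

We write $\precsim$ for Cuntz subequivalence and use the following facts \cite[\S2]{KR00}. One has $a\precsim b$ if and only if $(a-\delta)_+\precsim b$ for all $\delta>0$. If $a\le b+\delta 1$, then $(a-\delta)_+\precsim b$. One has $a+b\precsim a\oplus b$, with equivalence if $ab=0$. If $a$ lies in the closed ideal generated by some positive elements, then $(a-\delta)_+$ is subequivalent to a finite direct sum of copies of them.

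A completely positive (cp) map is \textbf{nuclear} if it is a positive multiple of a point-norm limit of maps $\beta\circ\alpha$, where $\alpha,\beta$ are cp contractions factoring through a matrix algebra. Nuclear maps are stable under sums, amplifications and composition with cp maps, and a contractive one is itself such a limit \cite[\S2.1, \S3.8]{BO08}.

\begin{thm}[{Local quantization, \cite[A.1.2]{Pop94}}]\label{thm:Popa}
Let $N\subset M$ be $\rm II_1$-factors, $S\subset M$ a finite set and $\eta>0$. There is a nonzero projection $e\in N$ with $\|eae-E_{N'\cap M}(a)e\|_2\le\eta\|e\|_2$ for all $a\in S$.
\end{thm}

Let $\Nbar=\bbN\cup\{\infty\}$. For $y\in KK(A,C(\Nbar)\otimes L)$ and $k\in\Nbar$, let $y(k)\in KK(A,L)$ be the evaluation at $k$.

\begin{thm}[{\cite[Theorem 3.5 and Corollary 5.2]{Dad05}}]\label{thm:Dadarlat}
Let $L$ be a separable nuclear C*-algebra. Suppose there is $y\in KK(L,C(\Nbar)\otimes L)$ with $y(k)=0$ for all $k\in\bbN$ and $y(\infty)=[\id_L]$. Then $L$ is $KK$-equivalent to $0$.
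\end{thm}

Indeed, the hypothesis says that $[\id_L]$ lies in the closure of $0$, so that $L$ is $KL$-equivalent to $0$. Dadarlat proves that $KL$-equivalent separable nuclear C*-algebras are $KK$-equivalent.

\begin{thm}\label{thm:class}
Consider unital, simple, separable, nuclear, infinite dimensional C*-algebras with a unique tracial state.
\begin{enumerate}[label=(\arabic*)]
\item If such an algebra has strict comparison, then it is $\cZ$-stable \cite{MS12}.
\item Those that are $\cZ$-stable and satisfy the UCT are classified by $(K_0,K_0^+,[1],K_1)$ together with the pairing of $K_0$ with the trace \cite{GLN20,EGLN,TWW17,CETWW21}.
\end{enumerate}
\end{thm}

\subsection{$\cC$-algebras}\label{sec:Calg}

It is convenient to collect a cyclic module C*-category, that is, a C*-algebra object \cite{JP17}, into a single algebra. Let $\bC$ be the AF algebra obtained by completing $\bigoplus_{X,Y}\cC(Y\to X)$, with composition as product, and put $p_X=\id_X$.

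\begin{defn}\label{defn:Calg}
A \textbf{$\cC$-algebra} is a C*-algebra $\bA\supset\bC$, in which the finite sums of the $p_X$ form an approximate unit, together with $*$-endomorphisms $a\mapsto a\otimes U$ for $U\in\cC$ such that:
\begin{enumerate}[label=(\arabic*)]
\item $a\otimes1=a$, $(a\otimes U)\otimes V=a\otimes UV$, and $f\otimes U=f\otimes\id_U$ for morphisms $f$ of $\cC$;
\item $(\id_X\otimes f)(a\otimes U)=(a\otimes V)(\id_Y\otimes f)$ for $a\in p_X\bA p_Y$ and $f\in\cC(U\to V)$.
\end{enumerate}
A \textbf{$\cC$-subalgebra} is a C*-subalgebra containing $\bC$ and stable under all the maps $\otimes U$.
\end{defn}

For $a\in p_1\bA p_1$ we put $a_X=a\otimes X$. By (2), the multiplier $\sum_Xa_X$ commutes with $\bC$. A \textbf{finite corner} of $\bA$ is a corner by a finite sum of the $p_X$. Since $\cC$ has direct sums, partial isometries in $\bC$ identify each finite corner, and each matrix algebra over one, with some $p_W\bA p_W$.

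\emph{From now until the end of Section~\ref{sec:main}, we fix an outer action $F$ of a countable UTC $\cC$ on $R$.} It defines a $\cC$-algebra $\bN$. Here $p_X\bN p_Y$ is the space of right $R$-linear maps $F(Y)\to F(X)$, and $a\otimes U$ is $a\boxtimes\id_{F(U)}$ transported by the tensorators. Thus $p_1\bN p_1=R$ and $p_X\bN p_1=F(X)$. The finite corners of $\bN$ are hyperfinite $\rm II_1$-factors, so $\bN$ is simple. Let $\Tr$ be the trace on the finite corners with $\Tr(p_1)=1$, and let $\|\cdot\|_2$ be its norm. Uniqueness of the trace gives $\Tr(a\otimes U)=\Tr(p_U)\Tr(a)$.

The subfactor $R_X=\{a_X:a\in R\}\subset p_X\bN p_X$ has finite index. Its relative commutant is $\cC(X\to X)$, because $F$ is outer. Let
\[
\Phi\colon\bN\to\bC
\]
be the trace preserving conditional expectation. For $a\in p_X\bN p_Y$, the element $\Phi(a)$ is the only element of $\bC$ in the $\|\cdot\|_2$-closed convex hull of $\{u_Xau_Y^*:u\in R\text{ unitary}\}$. Consequently
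\begin{equation}\label{eq:Phi}
\Phi(a\otimes U)=\Phi(a)\otimes U,\qquad\text{and in particular}\qquad \Phi(a_X)=\tau(a)p_X\quad(a\in R).
\end{equation}

\begin{lem}\label{lem:model}
Let $\bB\subset\bN$ be a simple $\cC$-subalgebra such that $A=p_1\bB p_1$ is weakly dense in $R$. Then $F_A(X)=p_X\bB p_1$ is a model of $F$, and $F_A$ is outer.
\end{lem}
\begin{proof}
The bimodule structure is $a\rhd\xi\lhd a'=a_X\xi a'$, and the inner product is $\xi^*\eta$. By simplicity, $p_X=\sum_j\xi_j\xi_j^*$ for finitely many $\xi_j\in F_A(X)$. These form a right Pimsner--Popa basis of both $F_A(X)$ and $F(X)$. The tensorator $\xi\boxtimes\eta\mapsto(\xi\otimes Y)\eta$ is isometric. It maps $F_A(X)\boxtimes F_A(Y)$ onto $F_A(XY)$, since $\zeta=\sum_j(\xi_j\otimes Y)\big((\xi_j\otimes Y)^*\zeta\big)$. Thus $F_A$ is a unitary tensor functor. Its values are dualizable, so they lie in $\fgpBim(A)$.

A bimodule map $F_A(Y)\to F_A(X)$ is left multiplication by some $T\in p_X\bB p_Y$ with $a_XT=Ta_Y$ for $a\in A$. By density this holds for all $a\in R$, so $T\in\cC(Y\to X)$.
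\end{proof}

\subsection{Augmented algebras}

\emph{We also fix a separable nuclear $\cC$-subalgebra $\bD\subset\bN$ that satisfies the UCT.} For instance, one may take $\bD=\bC$.

\begin{defn}
Let $\bA$ and $\bB$ be $\cC$-algebras containing $\bD$ as a $\cC$-subalgebra. A \textbf{$\bD$-map} $\bA\to\bB$ is a $*$-homomorphism that commutes with each $\otimes U$ and is the identity on $\bD$. An \textbf{augmented algebra} is such an algebra $\bA$ together with a $\bD$-map $\eps\colon\bA\to\bN$. A \textbf{morphism} of augmented algebras is a $\bD$-map that intertwines the augmentations. Subalgebras of $\bN$ are augmented by the inclusion.
\end{defn}

Let $(\bB_i)$ be a family of augmented algebras and $\cF$ a filter on the index set. We write $\prod_\cF\bB_i$ for the C*-algebra of bounded families modulo those whose norms tend to $0$ along $\cF$, and $[b_i]$ for the class of a family. Consider the bounded families that lie in a fixed finite corner and for which $\eps(b_i)$ converges in $\|\cdot\|_2$ along $\cF$. The closure of their classes is denoted by $(\bB_i)_\cF$. It is an augmented algebra, with $\eps[b_i]=\lim_\cF\eps(b_i)$.

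\section{A Toeplitz extension of the mapping cylinder}

\subsection{The construction}

\begin{construction}\label{const:flat}
Let $\bA$ be an augmented algebra, and put
\[
\bA^c=\{f\in C([0,1],\bA):f(1)\in\bD\}.
\]
This is a $\cC$-algebra under the pointwise operations, and it contains $\bD$ as the constant functions. Let $t$ be the coordinate on $[0,1]$, and define a cp map
\[
\psi\colon\bA^c\to\bA^c,\qquad\psi(f)=t\,\Phi(\eps(f(0))).
\]
It is $\bC$-bimodular, and it commutes with $\otimes U$ by \eqref{eq:Phi}. Let $\bA^\flat$ be the universal C*-algebra generated by $\bA^c$ and elements $z_X=p_Xz_Xp_X$, for $X\in\cC$, subject to
\begin{equation}\label{eq:rel}
z_X^*fz_Y=\psi(f)\qquad(f\in p_X\bA^cp_Y).
\end{equation}

The algebra $\bA^c$ embeds in $\bA^\flat$. To see this, let $\mathcal E=\bA^c\otimes_\psi\bA^c$ be the Stinespring correspondence of $\psi$. Represent $\bA^c$ on $\bA^c\oplus\mathcal E$, and let $z_X$ send $g\oplus\zeta$ to $0\oplus(p_X\otimes g)$. Then \eqref{eq:rel} holds, because functions vanishing at $0$ act as zero on $\mathcal E$.

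Expanding with \eqref{eq:rel} shows that $(fz_U-z_Vf)^*(fz_U-z_Vf)=0$ for $f\in\cC(U\to V)$. By universality, the rule $z_X\otimes U=z_{XU}$ therefore makes $\bA^\flat$ a $\cC$-algebra. There is a surjective $\bD$-map
\[
\ev\colon\bA^\flat\to\bA,\qquad f\mapsto f(0),\quad z_X\mapsto0,
\]
and we augment $\bA^\flat$ by $\eps\circ\ev$. A morphism $\theta\colon\bA\to\bB$ induces a morphism $\theta^\flat\colon\bA^\flat\to\bB^\flat$, given by $f\mapsto\theta\circ f$ and $z_X\mapsto z_X$.
\end{construction}

\begin{lem}\label{lem:structure}
Let $I=\{f\in\bA^c:f(0)=0\}$ and $\bK=\ker(\ev)\subset\bA^\flat$.
\begin{enumerate}[label=(\arabic*)]
\item We have $Iz_X=0$ and $z_X\bA^cz_Y=0$. The ideal $\bK$ is the closed span of $I$ and the elements $fz_Xg$, $(fz_Xg)^*$ and $fz_Xgz_Y^*f'$, where $f,f',g\in\bA^c$.
\item The ideal $\bK$ is generated by the elements $tp_X$, and $I$ is a full hereditary subalgebra of $\bK$.
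\item A $*$-homomorphism on $\bA^\flat$ is injective if its kernel lies in $\bK$ and it is injective on $I$. In particular $\bA^\flat\subset\bN^\flat$ whenever $\bD\subset\bA\subset\bN$.
\item If $\bA$ is separable and nuclear, then so is $\bA^\flat$, and $\bD\subset\bA^\flat$ is a $KK$-equivalence.
\end{enumerate}
\end{lem}
\begin{proof}
(1): For $f\in I$ we have $z_X^*f^*fz_X=0$. Since $z_X^*z_X=tp_X$, we have $z_X=\lim_nz_X(tp_X)^{1/n}$, and hence $z_X\bA^cz_Y=0$. So every word in the generators reduces to an element of $\bA^c$ or to one of the listed forms. The closed span in the statement is therefore an ideal $\bK'\subset\bK$ with $\bA^\flat=\bA^c+\bK'$. As $\bK\cap\bA^c=I$, we get $\bK'=\bK$.

(2): The ideal generated by the $tp_X$ contains $I$ and the $z_X$. By (1), $I\bA^\flat I\subset I$.

(3): A nonzero ideal of $\bK$ meets the full hereditary subalgebra $I$ nontrivially.

(4): The inclusion maps the extension $0\to I\to\bA^c\to\bA\to0$ to the extension $0\to\bK\to\bA^\flat\to\bA\to0$. The first consists of nuclear algebras. By (2), $\bK$ is nuclear and $I\subset\bK$ is a $KK$-equivalence. So $\bA^\flat$ is nuclear, and $\bA^c\subset\bA^\flat$ is a $KK$-equivalence by the five lemma. Finally, $\bD\subset\bA^c$ is a homotopy equivalence.
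\end{proof}

\subsection{The canonical contraction}

Put $m(s,t)=\max(s,2t-1)$ for $s,t\in[0,1]$.

\begin{prop}\label{prop:lift}
Every morphism $\theta\colon\bA^\flat\to(\bB_i)_\cF$ lifts to a morphism $\tilde\theta\colon\bA^\flat\to(\bB_i^\flat)_\cF$ with $\ev\circ\tilde\theta=\theta$. For $f\in\bA^c$, the element $\tilde\theta(f)$ is the image of the function $t\mapsto\theta\big(f(m(\,\cdot\,,t))\big)$ under the natural map $C([0,1],\prod_\cF\bB_i)\to\prod_\cF C([0,1],\bB_i)$.
\end{prop}
\begin{proof}
Put $\bE=\bA^\flat$. We first construct a morphism $\gamma\colon\bE\to\bE^\flat$ with $\ev\circ\gamma=\id$. Write $s$ and $z_X$ for the coordinate and the generators of $\bE$, and $t$ and $z'_X$ for those of $\bE^\flat$. As $t$ runs through $[0,\frac12]$ we shall rotate $z$ into $z'$, and as $t$ runs through $[\frac12,1]$ we shall push $s$ to $1$.

Define a $\bD$-map $\kappa\colon\bA^c\to\bE^c$ by $\kappa(f)(t)=f(m(\,\cdot\,,t))\in\bA^c$. This lies in $\bE^c$ because $\kappa(f)(1)$ is the constant $f(1)$. Define $u,v\in p_1\bE^cp_1$ by
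\[
u(t)=(1-2t)_+^{1/2}z_1,\qquad v(t)=w(\,\cdot\,,t)p_1,\qquad
w(s,t)^2=\begin{cases}2s&t\le\frac12,\\ m(s,t)/t&t\ge\frac12,\end{cases}
\]
with $w\ge0$. Note that $w$ is continuous, $u(1)=0$ and $v(1)=p_1$. Put $Z_X=u_X+z_X'v_X$.

Let $f\in p_X\bA^cp_Y$ and $c=\Phi(\eps(f(0)))$. Since $m(0,t)=0$ for $t\le\frac12$, the relations \eqref{eq:rel} in $\bE$ and in $\bE^\flat$ give
\[
u_X^*\kappa(f)u_Y=(1-2t)_+\,s\,c,\qquad v_X{z_X'}^*\kappa(f)z'_Yv_Y=t\,w^2c.
\]
The sum of these is $m(s,t)c=\kappa(\psi(f))$. For the cross terms, put $g=u_X^*\kappa(f)$. Then $\eps(g(0))=0$, because $\ev(z_X)=0$. Hence $(gz'_Y)^*(gz'_Y)=0$ by \eqref{eq:rel}, and the other cross term vanishes in the same way. So $Z_X^*\kappa(f)Z_Y=\kappa(\psi(f))$, and $\kappa$ extends to a $\bD$-map $\gamma$ with $\gamma(z_X)=Z_X$. We have $\ev\circ\gamma=\id$, so $\gamma$ is a morphism.

Next, there is a morphism $\nu\colon((\bB_i)_\cF)^\flat\to(\bB_i^\flat)_\cF$ that is given by the natural map on functions and sends $z_X$ to $[z_X]$. Indeed, if $\eps(b_i)\to b$ in $\|\cdot\|_2$ inside a finite corner, then $\Phi(\eps(b_i))\to\Phi(b)$ in norm, since the finite corners of $\bC$ are finite dimensional. So \eqref{eq:rel} is preserved. We take $\tilde\theta=\nu\circ\theta^\flat\circ\gamma$.
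\end{proof}

\subsection{Comparison}

From now on we write $\bP=\bN^\flat$. Its augmentation is $\ev$. For a positive element $a$ in a finite corner of an augmented algebra, put $d(a)=\Tr(\supp\eps(a))$. We say that the algebra has \textbf{comparison} if $d(a)<d(b)$ implies $a\precsim b$, for all $X$ and all positive $a,b$ in the corner of $p_X$.

\begin{prop}\label{prop:comparison}
The algebra $\bP$ has comparison.
\end{prop}
\begin{proof}
We first claim that if $b\in(p_X\bP p_X)_+$ and $\ev(b)\ne0$, then $k\precsim b$ for all $k\in\bK_+$. By Lemma~\ref{lem:structure}(2), and since $\cC$ has direct sums, it suffices to show that $tp_Y\precsim b$ for each $Y$.

Choose $\eta>0$ and a nonzero projection $q\in p_X\bN p_X$ with $\ev(b)\ge\eta q$. Choose a nonzero projection $e\in R$ with $\Tr(e_Y)\le\Tr(q)$, and $v\in p_X\bN p_Y$ with $v^*v=e_Y$ and $vv^*\le q$. Let $(u_n)$ be a weakly null sequence of unitaries in $eRe$, and put
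\[
v_n=v(u_n)_Y,\qquad w_n=(1-t)v_nz_Y\in\bP.
\]
Since $\Phi$ is normal on finite corners, $z_Z^*fw_n=t\Phi(p_Zf(0)v_n)\to0$ in norm for all $f\in\bN^c$ and all $Z$. By Lemma~\ref{lem:structure}(1), $kw_n\to0$ for all $k\in\bK$. Now $b-(1-t)\ev(b)\in\bK$, so
\[
\big\|w_n^*bw_n-t\Phi(v_n^*\ev(b)v_n)\big\|\to0 .
\]
By \eqref{eq:Phi}, $t\Phi(v_n^*\ev(b)v_n)\ge\eta\tau(e)\,tp_Y$. Therefore $tp_Y\precsim b$, which proves the claim.

Now suppose $d(a)<d(b)$. Choose a spectral projection of $\ev(b)$ for an interval $[\eta,\infty)$, $\eta>0$, whose trace exceeds $d(a)$. Split it as $q_1+q_2$, with $\Tr(q_1)\ge d(a)$ and $q_2\ne0$. Lift $q_1-q_2$ to a self-adjoint element of the hereditary subalgebra generated by $b$, and let $b_1,b_2$ be its positive and negative parts. Then $\ev(b_j)=q_j$ and $\ev(a)\precsim q_1$. Given $\delta>0$, choose $r$ with $\|\ev(a-r^*b_1r)\|<\delta$. Then $k=(a-r^*b_1r-\delta)_+$ lies in $\bK$, and $a\le r^*b_1r+k+\delta1$. By the claim,
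\[
(a-\delta)_+\precsim b_1\oplus k\precsim b_1\oplus b_2\precsim b_1+b_2\precsim b.\qedhere
\]
\end{proof}

\section{Realizing the extension in $R$}

\subsection{A lemma on hyperfinite subfactors}

\begin{lem}\label{lem:cutoff}
Let $N\subset M$ be a finite index inclusion of hyperfinite $\rm II_1$-factors and $\Phi=E_{N'\cap M}$. Let $S\subset M$ be a nonempty finite set of contractions, and let $\delta>0$. There are a positive contraction $h\in N$, an element $y\in N$, and a conditional expectation $\Psi$ of $M$ onto a finite dimensional subalgebra, such that for all $a\in S$:
\begin{enumerate}[label=(\arabic*)]
\item $\tau(\supp h)<\delta$, and the spectrum of $h$ is $\delta$-dense in $[0,1]$;
\item $\|ha-ah\|\le\delta$ and $\|(1-h)(a-\Psi(a))\|\le\delta$;
\item $y^*y=h$, $hy=0$ and $\|y^*ay-h\Phi(a)\|\le\delta$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume $S=S^*$. Put $\lambda=[M:N]$. For a projection $b\in M$, let $\hat b\in N$ be the support of $E_N(b)$. Then $b\le\hat b$, since $E_N$ is faithful. In the basic construction, $\hat be_N$ is the support of $e_Nbe_N$. Comparing traces gives $\tau(\hat b)\le\lambda\tau(b)$.

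\emph{The range of $y$.} Let $e_0\in N$ be given by Theorem~\ref{thm:Popa}, for some $\eta$ with $|S|\lambda\eta^2<\delta^2$. Put $r_a=e_0ae_0-\Phi(a)e_0$, and let $b_a\le e_0$ be the spectral projection of $|r_a|$ for $(\delta,\infty)$. Then $\tau(b_a)\le\eta^2\delta^{-2}\tau(e_0)$. So $e=e_0-\bigvee_{a\in S}\hat b_a$ is a nonzero projection in $N$, and
\begin{equation}\label{eq:e}
\|eae-\Phi(a)e\|=\|er_ae\|\le\delta\qquad(a\in S).
\end{equation}

\emph{The cutoff.} Fix an integer $L>\max(2,2/\delta)$, put $C=2+|S|\lambda$, and choose $\rho>0$ with $C^L\rho<\min(\delta,\tau(e)/2)$. By hyperfiniteness, choose $\Psi$ so that the norms $\|a-\Psi(a)\|_2$ are as small as we please. Let $c_a$ be the spectral projection of $|(a-\Psi(a))^*|$ for $(\delta,\infty)$. For suitable $\Psi$, there is a nonzero projection $q_0\in N$ with $\tau(q_0)\le\rho$ that dominates every $\hat c_a$. Then $\|(1-q_0)(a-\Psi(a))\|\le\delta$ for $a\in S$.

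Choose projections $q_0<q_1<\dots<q_{L-1}$ in $N$ such that $q_{j+1}aq_j=aq_j$ for $a\in S$, and $\tau(q_{j+1})\le C\tau(q_j)$. This is possible, because it suffices that $q_{j+1}\ge\hat b$ for the range projection $b$ of each $aq_j$. Put
\[
h=\frac1L\sum_{j=0}^{L-1}q_j.
\]
Then (1) holds. Each $a\in S$ is block tridiagonal with respect to the partition $q_0,\ q_1-q_0,\ \dots,\ 1-q_{L-1}$, on which $h$ takes the values $1,\ 1-\frac1L,\ \dots,\ 0$. So $\|ha-ah\|\le2/L$. Since $1-h=(1-h)(1-q_0)$, we get (2).

Finally, $e\wedge(1-q_{L-1})$ has larger trace than $q_{L-1}$. Choose a partial isometry $u\in N$ with $u^*u=q_{L-1}$ and $uu^*\le e\wedge(1-q_{L-1})$, and put $y=uh^{1/2}$. Then $y^*y=h$ and $hy=0$. As $\Phi(a)$ commutes with $N$, we have $y^*ay-h\Phi(a)=y^*(eae-\Phi(a)e)y$. Now (3) follows from \eqref{eq:e}.
\end{proof}

\subsection{Approximate endomorphisms of $\bP$}

The next proposition is the key step. It moves finitely many elements of $\bP$ to a position where they have nuclear approximations. Their norms and algebraic relations are almost unchanged, and their images in $\bN$ move only slightly in $\|\cdot\|_2$.

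\begin{prop}\label{prop:phi}
There are an ultrafilter $\omega$ and a morphism $\varphi\colon\bP\to(\bP)_\omega$ with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item The morphism $\ev\circ\varphi\colon\bP\to(\bN)_\omega$ is injective. In particular $\varphi$ is isometric.
\item For every finite set $S\subset p_1\bP p_1$ and $\delta>0$, there are nuclear cp contractions $\sigma_i\colon p_1\bP p_1\to p_1\bP p_1$ with $\|\varphi(x)-[\sigma_i(x)]\|<\delta$ for $x\in S$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider the directed set of pairs $i=(S,\delta)$, where $S$ is a nonempty finite set of contractions in a finite corner of $\bN$ and $\delta>0$. Let $\omega$ be an ultrafilter that contains all tails. Given $i$, choose a partial isometry $V\in\bC$ that identifies a finite corner containing $S$ with some $p_W\bN p_W$. Apply Lemma~\ref{lem:cutoff} to $R_W\subset p_W\bN p_W$, the set $VSV^*$, and $\delta$. We obtain $h_i,y_i\in R$ and a nuclear cp contraction $\Psi_i=V^*\Psi(V\cdot V^*)V$ on $\bN$.

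We regard elements of $R$ as multipliers of $\bN$, as in Section~\ref{sec:Calg}. They commute with $V$. So for every $a\in\bN$, the norms of
\begin{equation}\label{eq:asym}
h_ia-ah_i,\qquad(1-h_i)(a-\Psi_i(a)),\qquad y_i^*ay_i-h_i\Phi(a)
\end{equation}
tend to $0$ along $\omega$. Moreover $h_iy_i=0$, and $\tau(\supp h_i)\to0$.

\medskip\noindent(1): By \eqref{eq:asym}, the rule $g\otimes a\mapsto[g(h_i)a]$ defines a $\bD$-map $\Theta$ on $C[0,1]\otimes\bN$. It is injective, because $\bN$ is simple and $\|g(h_i)\|\to\|g\|$. Restrict it to $\bN^c$. Since $y_i^*g(h_i)=g(0)y_i^*$, the third term in \eqref{eq:asym} shows that the elements $[y_ip_X]$ satisfy \eqref{eq:rel}. So $\Theta$ extends to $\bP$, with $\Theta(z_X)=[y_ip_X]$.

In $\|\cdot\|_2$ we have $y_ip_X\to0$, and $g(h_i)a\to g(0)a$ for $a$ in a finite corner. Thus $\Theta\colon\bP\to(\bN)_\omega$ is a morphism, and its kernel lies in $\bK$. It is injective by Lemma~\ref{lem:structure}(3). Let $\varphi=\tilde\Theta$ be given by Proposition~\ref{prop:lift}. Then (1) holds, and
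\begin{equation}\label{eq:phi}
\varphi(g\otimes a)=[g(H_i)a]\quad\text{for }g\otimes a\in\bN^c,\qquad\text{where }H_i(t)=m(h_i,t).
\end{equation}

\medskip\noindent(2): Call a cp map into $\prod_\omega\bP$ \emph{good} if it is a point-norm limit of maps $x\mapsto[\sigma_i(x)]$, where the $\sigma_i$ are nuclear cp maps into $\bP$ of uniformly bounded norm. Good maps are stable under sums, precomposition with cp maps, and point-norm limits. If $\sigma$ is good and $W$ is a row over $\prod_\omega\bP$, then $W\sigma^{(n)}(\cdot)W^*$ is good, where $\sigma^{(n)}$ is the amplification.

We first show that $\varphi|_{\bN^c}$ is good. Let $g_0,\dots,g_L$ be the piecewise linear partition of unity on $[0,1]$ with $g_l(l/L)=1$. For $f\in\bN^c$, the sum $\sum_lg_l\otimes f(l/L)$ tends to $f$ as $L\to\infty$, and each term lies in $\bN^c$. It therefore suffices to treat each map $f\mapsto\varphi(g_l\otimes f(l/L))$.

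Let $l<L$. Then $g_l(H_i)\le L(1-H_i)\le L(1-h_i)$. So \eqref{eq:asym} and \eqref{eq:phi} give
\[
\varphi(g_l\otimes a)=\big[g_l(H_i)^{1/2}\,\Psi_i(a)\,g_l(H_i)^{1/2}\big]\qquad(a\in\bN).
\]
The entries on the right vanish at $t=1$, so they define nuclear cp maps $\bN\to\bN^c$. For $l=L$ and $a\in\bD$, we have $\varphi(g_L\otimes a)=[g_L(H_i)^{1/2}a\,g_L(H_i)^{1/2}]$. These entries take the value $a$ at $t=1$. They define cp maps $\bD\to\bN^c$, which are nuclear because $\bD$ is. Hence $\varphi|_{\bN^c}$ is good.

Now we pass to $p_1\bP p_1$. By Lemma~\ref{lem:structure}(2), the ideal $p_1\bK p_1$ has an approximate unit consisting of finite sums $e=\sum_jw_jw_j^*$, with $w_j$ in the closed span of $p_1\bP I$ \cite[Theorem 2.1]{Bro77}. Taking convex combinations, we may assume that it is quasicentral in $p_1\bP p_1$. The map $\chi(x)=(1-t)\ev(x)$ is cp with values in $\bN^c$, and $x-\chi(x)\in p_1\bK p_1$. So, along this approximate unit,
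\[
x=\lim_e\Big(\sum_{j,k}w_j\,(w_j^*xw_k)\,w_k^*+(p_1-e^2)^{1/2}\chi(x)(p_1-e^2)^{1/2}\Big)\qquad(x\in p_1\bP p_1).
\]
The map $x\mapsto(w_j^*xw_k)_{j,k}$ is cp, and its values are matrices over $I\subset\bN^c$. Applying $\varphi$, we conclude that $\varphi|_{p_1\bP p_1}$ is good.

To obtain (2), add $p_1$ to $S$, choose nuclear cp maps $\sigma_i$ for a much smaller $\delta$, and compress them by $p_1$. Then divide each by $\max(1,\|\sigma_i(p_1)\|)$.
\end{proof}

\section{Construction of the models}\label{sec:main}

We now prove the following theorem, from which all our results follow.

\begin{thm}\label{thm:main}
Let $F$ be an outer action of a countable UTC $\cC$ on $R$. Let $\bD\subset\bN$ be a separable nuclear $\cC$-subalgebra that satisfies the UCT. Then there is a $\cC$-subalgebra $\bD\subset\bB\subset\bN$ such that:
\begin{enumerate}[label=(\arabic*)]
\item $\bB$ is simple, separable and nuclear, and it has comparison;
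\item $A=p_1\bB p_1$ is weakly dense in $R$, has a unique tracial state, and is $\cZ$-stable;
\item the inclusion $\bD\subset\bB$ is a $KK$-equivalence.
\end{enumerate}
\end{thm}

\subsection{The space of approximations}

Choose pairs of objects $(X_j,Y_j)_{j\in\bbN}$ so that each pair occurs infinitely often. Let $\bG$ be the universal $\cC$-algebra generated by $\bD$ and contractions $x_j\in p_{X_j}\bG p_{Y_j}$. In other words, $\bG$ is the universal C*-algebra on $\bD$ and contractions $x_j\otimes U$, subject to the relations in Definition~\ref{defn:Calg}. It is separable, and $\bD$-maps $\bG\to\bA$ correspond to arbitrary choices of contractions in the spaces $p_{X_j}\bA p_{Y_j}$. By lifting these contractions, we see that every $\bD$-map $\bG\to(\bB_i)_\cF$ has the form $x\mapsto[\pi_i(x)]$ for $\bD$-maps $\pi_i\colon\bG\to\bB_i$. Call an element of $\bG$ \textbf{finitary} if it lies in the $\cC$-subalgebra generated by $\bD$ and finitely many $x_j$. Such elements are dense.

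A \textbf{point} $\xi$ consists of a C*-seminorm $\|\cdot\|_\xi$ on $\bG$ and a $\bD$-map $\eps_\xi\colon\bG\to\bN$ such that
\[
\|x\otimes U\|_\xi\le\|x\|_\xi\qquad\text{and}\qquad\|\eps_\xi(x)\|\le\|x\|_\xi\qquad(x\in\bG,\ U\in\cC).
\]
It determines a quotient $q_\xi\colon\bG\to\bB_\xi$, and $\bB_\xi$ is an augmented algebra. We topologize the set of points by pointwise convergence of the seminorms and $\|\cdot\|_2$-convergence of each $\eps_\xi(x_j)$. It is a closed subset of the product of a compact metrizable space with countably many complete metric spaces, so it is a Baire space, as is any closed subset. For $x$ in a finite corner, $\xi\mapsto\eps_\xi(x)$ is $\|\cdot\|_2$-continuous.

Each $\bD$-map $\pi\colon\bG\to\bP$ defines a point $\xi_\pi=(\|\pi(\cdot)\|,\ev\circ\pi)$. Let $\cX$ be the closure of the set of these points. We shall use two ways of moving inside $\cX$. Let $O\subset\cX$ be an open set containing $\xi_\pi$, and let $T$ be a finite set of finitary elements.

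\begin{itemize}
\item\textbf{Reassignment.} If $\pi'$ agrees with $\pi$ on sufficiently many generators, then $\xi_{\pi'}\in O$ and $\pi'|_T=\pi|_T$. The remaining generators may be sent anywhere. So we can arrange that $\pi'(\bG)$ contains any given countable subset of $\bP$. We can also arrange that $\pi'(\bG)=\bA^\flat$ for some separable $\cC$-subalgebra $\bD\subset\bA\subset\bN$, because the union of these algebras $\bA^\flat$ is all of $\bP$.

\item\textbf{Cutting.} Write $\varphi\circ\pi=[\pi_i]$, with $\varphi$ as in Proposition~\ref{prop:phi}. Since $\varphi$ is an isometric morphism, $\xi_{\pi_i}\to\xi_\pi$ along $\omega$. So $\xi_{\pi_i}\in O$ for $\omega$-most $i$.
\end{itemize}

\subsection{Generic properties}

\begin{lem}\label{lem:generic}
There is a point $\xi\in\cX$ such that $\bB=\bB_\xi$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item The algebra $\eps(p_1\bB p_1)$ is weakly dense in $R$.
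\item The augmentation $\eps\colon\bB\to\bN$ is injective.
\item The algebra $\bB$ has comparison.
\item The quotient map $p_1\bG p_1\to p_1\bB p_1$ is nuclear.
\item There is a $*$-homomorphism $\Gamma\colon\bB\to\ell^\infty(\bB^\flat)/c_0(\bB^\flat)$ such that $\Gamma|_\bD$ and $\ev\circ\Gamma$ are the diagonal embeddings.
\end{enumerate}
\end{lem}
\begin{proof}
We show that each property holds on a countable intersection of dense open subsets of $\cX$. To prove that a set is dense, it is enough to approximate the points $\xi_\pi$. Below, $\delta$ ranges over the rationals in $(0,1)$.

Let $\cP$ be a countable set of finitary positive contractions that is dense in the positive contractions of each $p_X\bG p_X$, and stable under $x\mapsto(x-\delta)_+$. For any $\xi$, each positive contraction $b\in p_X\bB_\xi p_X$ is then a norm limit of elements $q_\xi(y)\precsim b$ with $y\in\cP$.

\medskip\noindent(a): Let $a$ range over a countable $\|\cdot\|_2$-dense subset of $R$. The condition that $\|\eps_\xi(x)-a\|_2<\delta$ for some $x\in p_1\bG p_1$ is open. It is dense by reassignment, since $(1-t)a\in\bP$.

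\medskip\noindent(b): For $x\in\cP$, the condition
\[
\|x\|_\xi<\delta\qquad\text{or}\qquad\Tr(\eps_\xi(x))>0
\]
is open. It is dense by cutting. Indeed, if $\pi(x)\ne0$, then $\ev(\pi_i(x))\ne0$ for $\omega$-most $i$, by Proposition~\ref{prop:phi}(1). If all these conditions hold, then $\ker\eps$ contains no nonzero element of $q_\xi(\cP)$. Hence $\ker\eps=0$.

\medskip\noindent(c): Let $f_\delta(r)=\min(r/\delta,1)$. For $x,y\in\cP\cap p_X\bG p_X$, the condition
\[
\Tr\eps_\xi(f_\delta(x))>\Tr\eps_\xi(y)-\delta\qquad\text{or}\qquad\|r^*yr-x\|_\xi<2\delta\ \text{ for some }r\in\bG
\]
is open. If the first alternative fails at $\xi_\pi$, then $d((\pi(x)-\delta)_+)<d(\pi(y))$. Proposition~\ref{prop:comparison} then provides $r\in\bP$ with $\|r^*\pi(y)r-\pi(x)\|<2\delta$. So the condition is dense, by reassignment.

Suppose all these conditions hold, and let $a,b\in p_X\bB p_X$ be positive contractions with $d(a)<d(b)$. Replacing $b$ by some $b^{1/n}$, we may assume $\Tr\eps(b)>d(a)+3\eta$ for some $\eta>0$. Let $\delta<\eta$. Choose $x,y\in\cP\cap p_X\bG p_X$ such that $\|q_\xi(x)-a\|<\delta$, $q_\xi(y)\precsim b$, and
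\[
\Tr\eps_\xi(f_\delta(x))\le d(a)+\eta,\qquad\Tr\eps_\xi(y)\ge\Tr\eps(b)-\eta.
\]
Then the first alternative fails, and the second gives $(a-3\delta)_+\precsim q_\xi(y)\precsim b$. So $a\precsim b$.

\medskip\noindent(d): Let $T$ range over the finite subsets of a countable dense set of finitary elements of $p_1\bG p_1$. Consider the condition that there are cp contractions $\alpha\colon p_1\bG p_1\to M_n$ and $\beta\colon M_n\to p_1\bG p_1$, for some $n$, with
\[
\|x-\beta\alpha(x)\|_\xi<\delta\qquad(x\in T).
\]
It is open. To see that it is dense, start from $\xi_\pi\in O$ and cut. By Proposition~\ref{prop:phi}(2), there are an index $i$ with $\xi_{\pi_i}\in O$, and cp contractions $\alpha_0\colon p_1\bP p_1\to M_n$ and $\beta_0\colon M_n\to p_1\bP p_1$, such that
\[
\|\pi_i(x)-\beta_0\alpha_0(\pi(x))\|<\delta\qquad(x\in T).
\]
Reassign $\pi_i$ to a map $\pi'$ whose range contains $\beta_0(M_n)$. By the Choi--Effros theorem, $\beta_0$ lifts through $\pi'$ to a cp contraction $\beta$. With $\alpha=\alpha_0\circ\pi$, the condition holds at $\xi_{\pi'}\in O$.

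\medskip\noindent(e): Let $T$ range over the finite subsets of a countable dense subset of $\bG$. Let $V(T,\delta)$ be the set of $\xi$ for which there is a $\bD$-map $\Lambda\colon\bG\to\bB_\xi^\flat$ with
\[
\|\ev(\Lambda(x))-q_\xi(x)\|<\delta\qquad\text{and}\qquad\|\Lambda(x)\|<\|x\|_\xi+\delta\qquad(x\in T).
\]
We claim that $\xi_\pi$ is an interior point of $V(T,\delta)$ whenever $\pi(\bG)=\bA^\flat$. Such points are dense by reassignment.

Let $\xi_k\to\xi_\pi$, and let $\cF$ be the cofinite filter on $\bbN$. Then $\pi(x)\mapsto[q_{\xi_k}(x)]$ is a morphism $\theta\colon\bA^\flat\to(\bB_{\xi_k})_\cF$. Let $\tilde\theta$ be given by Proposition~\ref{prop:lift}, and write $\tilde\theta\circ\pi=[\Lambda_k]$ for $\bD$-maps $\Lambda_k\colon\bG\to\bB_{\xi_k}^\flat$. Then $\|\ev(\Lambda_k(x))-q_{\xi_k}(x)\|\to0$ and $\limsup_k\|\Lambda_k(x)\|\le\|\pi(x)\|=\lim_k\|x\|_{\xi_k}$. So $\xi_k\in V(T,\delta)$ for large $k$, which proves the claim.

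If $\xi$ lies in every $V(T,\delta)$, choose $T_k$ increasing with dense union, $\delta_k\to0$, and corresponding maps $\Lambda_k$. Then $\Gamma(q_\xi(x))=[\Lambda_k(x)]$ is well-defined and satisfies (e).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\bB$ be given by Lemma~\ref{lem:generic}. By (b) we regard it as a $\cC$-subalgebra of $\bN$. By (a), $A=p_1\bB p_1$ is weakly dense in $R$.

\medskip\noindent\emph{Simplicity and the trace.} Comparison extends to matrices over finite corners, because $\cC$ has direct sums. If $b\in(p_X\bB p_X)_+$ is nonzero, then $d(b)>0$, so each $p_Y$ is subequivalent to a finite direct sum of copies of $b$. Hence $\bB$ is simple.

Let $\sigma$ be a tracial state on $A$, with dimension function $d_\sigma$, and let $a\in A_+$. If $d(a)<k/n$, then $a^{\oplus n}\precsim p_1^{\oplus k}$, and so $d_\sigma(a)\le k/n$. Thus $d_\sigma\le d$. Integrating over the cut-downs $(a-r)_+$ gives $\sigma(a)\le\tau(a)$. As both are states, $\sigma=\tau$. In particular $A$ has strict comparison.

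\medskip\noindent\emph{Nuclearity.} We use the standard fact that the range of a nuclear surjection is nuclear (cf.\ \cite{BK97}), and recall the argument. Put $G=p_1\bG p_1$, and let $\rho$ be a unital representation of $A$ on $H$. By (d), the product representation of $G\odot\rho(A)'$ on $H$ is continuous for the minimal tensor norm. Extend it to a unital cp map on $G\otimes_{\min}B(H)$ by Arveson's theorem. Its restriction to $1\otimes B(H)$ is a conditional expectation onto $\rho(A)'$. Hence $\rho(A)''$ is injective for every $\rho$, and $A$ is nuclear. So is $\bB$, since $p_1$ is full. By Theorem~\ref{thm:class}(1), $A$ is $\cZ$-stable. This proves (1) and (2).

\medskip\noindent\emph{$K$-theory.} By Lemma~\ref{lem:structure}(4), $\bB^\flat$ is separable and nuclear, and $\bD\subset\bB^\flat$ is a $KK$-equivalence. In particular $\bB^\flat$ satisfies the UCT. Let $j\colon\bD\to\bB$ be the inclusion, and let $\Gamma$ be as in (e).

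The diagonal embedding $\bB^\flat\to\ell^\infty(\bB^\flat)/c_0(\bB^\flat)$ is injective on $K$-theory. Hence so is $\Gamma\circ j$, and therefore $j_*$ is injective. Let $b$ be a projection or a unitary in a matrix algebra over the unitization of $\bB$. Then $\Gamma(b)$ lifts to a sequence of projections or unitaries $b_k$, and $\ev(b_k)\to b$. So $[b]=\ev_*[b_k]$ for large $k$. Thus $\ev_*$ is surjective, and hence so is $j_*$.

\medskip\noindent\emph{$KK$-equivalence.} Call a separable C*-algebra $L$ \emph{acyclic} if $K_*(L)=0$. Then $C(\Nbar)\otimes L$ is also acyclic. We claim that for acyclic $L$ and $x\in KK(\bB,L)$, there is $y\in KK(\bB,C(\Nbar)\otimes L)$ with $y(k)=0$ for all $k\in\bbN$ and $y(\infty)=x$.

The map $\Gamma$ is injective, so the preimage $E\subset\ell^\infty(\bB^\flat)$ of $\Gamma(\bB)$ is a semisplit extension
\[
0\to c_0(\bB^\flat)\to E\xrightarrow{\ q\ }\bB\to0 .
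\]
Since $c_0(\bB^\flat)$ satisfies the UCT, $q^*\colon KK(\bB,L')\to KK(E,L')$ is an isomorphism for every acyclic $L'$. Applying $\ev$ to each coordinate defines a $*$-homomorphism $\mu\colon E\to C(\Nbar)\otimes\bB$ whose value at $\infty$ is $q$. Define $y$ by
\[
q^*y=\mu^*(\id_{C(\Nbar)}\otimes x).
\]
Evaluating at $\infty$ gives $q^*(y(\infty))=q^*x$. For $k\in\bbN$, the class $q^*(y(k))$ factors through $KK(\bB^\flat,L)=0$. The claim follows, since $q^*$ is injective.

The mapping cone $C_j$ of $j$ is separable, nuclear and acyclic. As $\bD$ satisfies the UCT, the mapping cone sequence gives an isomorphism $KK(C_j,L)\cong KK(\bB,SL)$, natural in acyclic $L$. By the claim, $C_j$ satisfies the hypothesis of Theorem~\ref{thm:Dadarlat}. So $C_j$ is $KK$-equivalent to $0$, and $j$ is a $KK$-equivalence. This proves (3).\qed

\section{Examples and some applications}

\subsection{AF models}

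\begin{thm}[{Theorem~\ref{thmalpha:AF}}]\label{thm:AF}
Every action $F$ of a countable UTC $\cC$ on $R$ has a model $F_A$ on a simple unital AF algebra $A$ with a unique trace. If $F$ is outer, then so is $F_A$, and one can arrange that $K_0(A)$ is the rational vector space with basis $\{[F_A(X)]\}_{X\in\Irr(\cC)}$.
\end{thm}
\begin{proof}
If $F$ is not outer, replace $\cC$ by the full subcategory of $\fgpBim(R)$ generated by its image. This is a countable UTC acting outerly, and a model for it gives a model of $F$. So assume that $F$ is outer.

Let $\cQ\subset R$ be a unital copy of the universal UHF algebra. As an algebra of multipliers of $\bN$ it commutes with $\bC$, so the closed span $\bD$ of $\bC\cQ$ is isomorphic to $\bC\otimes\cQ$. This is an AF $\cC$-subalgebra of $\bN$. Let $\bB$ and $A$ be given by Theorem~\ref{thm:main}. By Lemma~\ref{lem:model}, we obtain an outer model on $A$.

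The algebra $A$ is Morita equivalent to $\bB$. So it satisfies the UCT, $K_1(A)=0$, and $K_0(A)\cong K_0(\bD)=\bigoplus_{X\in\Irr(\cC)}\bbQ[p_X]$. By comparison, a nonzero class is positive exactly when its trace is positive. The range of the trace contains $\bbQ$, so $K_0(A)$ is a simple dimension group with a unique state. By \cite{EHS80}, it is the scaled ordered $K_0$-group of a simple unital AF algebra, which then has a unique trace. By Theorem~\ref{thm:class}(2), $A$ is isomorphic to this algebra.
\end{proof}

Note that $A$ depends, up to isomorphism, only on the right dimensions of the bimodules $F(X)$. We do not claim that $F_A$ is an inductive limit of actions on finite dimensional algebras.

\begin{cor}\label{cor:equivalence}
A countable UTC acts on $R$ if and only if it acts on some infinite dimensional simple unital AF algebra with a unique trace.
\end{cor}
\begin{proof}
One direction is Theorem~\ref{thm:AF}. Conversely, let $F_A$ be an action on such an algebra $A$, whose tracial closure is $R$. The right module endomorphisms of $F_A(X)\boxtimes_AR$ form a $\rm II_1$-factor. Its trace pulls back to the unique trace of $A$, so the left action of $A$ extends normally to $R$. The morphisms and tensorators extend as well.
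\end{proof}

\subsection{Hyperfinite subfactors}

\begin{cor}[{Corollary~\ref{coralpha:subfactor}}]\label{cor:subfactor}
Let $N\subset M$ be a finite index inclusion of hyperfinite $\rm II_1$-factors. There are simple unital monotracial AF algebras $A\subset B$, weakly dense in $N$ and $M$, such that $E_N$ restricts to a conditional expectation $B\twoheadrightarrow A$ of Watatani index $[M:N]$. The two inclusions have the same standard invariant.
\end{cor}
\begin{proof}
Identify each of $N$ and $M$ with $R$, so that $X={}_NM_M$ becomes an object of $\fgpBim(R)$. Let $\cC$ be the full subcategory that it generates. Then $N\subset M$ is the inclusion $R\cong R_X\subset p_X\bN p_X$. Take $\bB$ as in the proof of Theorem~\ref{thm:AF}, and put $A=p_1\bB p_1$ and $B=p_X\bB p_X$. Then $B$ is Morita equivalent to $A$, so it is simple, AF and monotracial. It is weakly dense in $M$, because $F(X)=F_A(X)R$.

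Let $r\in\cC(1\to X\bar X)$ be an isometry proportional to one half of a solution of the conjugate equations. Then $E(b)=r^*(b\otimes\bar X)r$ is a faithful normal conditional expectation $M\to N$, and $E(B)=A$. The map $b\mapsto(b\otimes\bar X)r$ identifies $M$ with $F(X\bar X)$ and $B$ with $F_A(X\bar X)$, as right modules with inner product $E(b^*b')$. Hence $B$ contains a finite Pimsner--Popa basis $\{b_j\}$ for $E$ on $M$.

We have $E=E_N(k\cdot k)$ for an invertible positive $k\in N'\cap M=\cC(X\to X)\subset B$. Thus $E_N(B)=A$, and $\{b_jk\}\subset B$ is a Pimsner--Popa basis for $E_N$ on both $B$ and $M$. So the indices agree. Both standard invariants are given by the morphism spaces between alternating tensor powers of $X$ and $\bar X$. These agree because $F_A$ is fully faithful.
\end{proof}

An isomorphism between monotracial inclusions extends to their weak closures. So by \cite{BNP07}, there is a continuum of pairwise non-isomorphic irreducible inclusions of simple monotracial AF algebras, all of index $6$ and with the same standard invariant.

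\begin{cor}[{Corollary~\ref{coralpha:discrete}}]\label{cor:discrete}
Let $R\overset{E}{\subset}M$ be an extremal irreducible discrete subfactor with separable predual. There is an irreducible C*-discrete inclusion $A\overset{E}{\subset}B$, weakly dense in $R\subset M$ and with the same standard invariant, where $A$ is a simple unital monotracial AF algebra.
\end{cor}
\begin{proof}
By \cite{JP19}, there are an outer action $F$ of a countable UTC $\cC$ on $R$ and a connected W*-algebra object $\bbM$ such that $M$ is the weak closure of the algebraic crossed product $\bigoplus_{X\in\Irr(\cC)}F(X)\otimes\bbM(X)$. The expectation $E$ is the projection onto the unit component.

Let $F_A$ be the model from Theorem~\ref{thm:AF}. It is stable under the tensorators, and under the conjugation $\xi\mapsto(\xi^*\otimes\bar X)r$, where $r\in\cC(1\to X\bar X)$. So $\bigoplus_XF_A(X)\otimes\bbM(X)$ is a $*$-subalgebra of $M$, namely the algebraic crossed product for $F_A$. Its norm closure $B$ is weakly dense, because $F(X)=F_A(X)R$. Since $E|_B$ is a faithful conditional expectation onto $A$, the algebra $B$ is the reduced crossed product $A\rtimes_{F_A,r}\bbM$. By \cite[Theorem A]{HPN}, $A\subset B$ is irreducible and C*-discrete, with standard invariant $(\cC,\bbM)$.
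\end{proof}

\subsection{Groups and quantum groups}

A countable discrete quantum group is given by a countable UTC $\cC$ and a fiber functor $X\mapsto H_X$. An action of it on $R$ is a family of unital normal $*$-homomorphisms $\alpha_X\colon R\to B(H_X)\otimes R$, natural in $X$, with $\alpha_1=\id$ and $\alpha_{XY}=(\id\otimes\alpha_Y)\circ\alpha_X$. It defines an action of $\cC$ by the bimodules $F(X)=H_X\otimes R$, with left action $\alpha_X$. We call $\alpha$ \textbf{outer} if $F$ is. For a group, the $\alpha_X$ with $X$ irreducible are the automorphisms of the action, and outerness has its usual meaning.

\begin{thm}[{Theorem~\ref{thmalpha:Z}}]\label{thm:Z}
Let $\alpha$ be an outer action of a countable discrete quantum group on $R$. There is a weakly dense unital C*-subalgebra $A\subset R$ such that $A\cong\cZ$ and $\alpha_X(A)\subset B(H_X)\otimes A$ for all $X$. In the case of a group, $\alpha_g(A)=A$ for all $g$.
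\end{thm}
\begin{proof}
Here $p_X\bN p_Y=B(H_Y,H_X)\otimes R$, and the map $\otimes U$ is $\id\otimes\alpha_U$. Let $\bD$ be the closure of $\bigoplus_{X,Y}B(H_Y,H_X)\otimes1$. This is a $\cC$-subalgebra isomorphic to the compact operators, and $p_1$ is a minimal projection in it.

Let $\bB$ and $A$ be given by Theorem~\ref{thm:main}. Since $\bB\supset\bD$, we have $p_X\bB p_X=B(H_X)\otimes A$. So $\alpha_X(A)=A\otimes X\subset B(H_X)\otimes A$. The algebra $A$ is simple, nuclear, monotracial and $\cZ$-stable. It satisfies the UCT, with $K_0(A)=\bbZ[1]$ and $K_1(A)=0$. By Theorem~\ref{thm:class}(2), $A\cong\cZ$.
\end{proof}

\end{document}
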